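\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{The Translative Covering Density of Octahedra is $9/8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every covering of three-dimensional space by translates of a regular octahedron has density at least $9/8$. The body-centered cubic covering attains this value, and no other periodic covering does. The value $9/8$ was known to be optimal among lattice coverings, while the known lower bound for arbitrary translates was $1+6.6\times10^{-8}$. The proof is elementary and uses no computer.
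\end{abstract}
\maketitle

\section{Introduction}
Of the five Platonic solids, only the cube tiles the Euclidean space $\E^3$. For the long history of the belief that the tetrahedron does so too, see \cite{Lagarias}. For each of the other four solids one therefore asks: \emph{How densely can it be packed, and how thinly can it cover the space}? In 1904, H. Minkowski \cite{Minkowski} found that the densest lattice packing of regular octahedra has density $18/19$. The covering questions have proved much harder, especially when no lattice structure is assumed.

Let $K$ be a convex body in $\E^n$ and let $X$ be a discrete set, meaning that every bounded set contains only finitely many of its points. If $K+X=\E^n$, we call $K+X$ a \emph{translative covering}, and we define its density as
\[
\liminf_{\ell\to\infty}\frac{|X\cap[-\ell,\ell]^n|\cdot\vol(K)}{(2\ell)^n}.
\]
The covering is \emph{periodic} if $X$ is a finite union of translates of a lattice. We write $\theta^t(K)$ for the infimum of the densities of all translative coverings, and $\theta^l(K)$ for the infimum when $X$ is a lattice. Thus $1\le\theta^t(K)\le\theta^l(K)$. Let $B_n$ be the $n$-dimensional unit ball and let $T_n$ be an $n$-dimensional simplex.

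In $\E^2$, many exact values are available. R. Kershner \cite{Kershner} showed in 1939 that $\theta^t(B_2)=2\pi/\sqrt{27}$, and L. Fejes T\'oth \cite{FejesToth} showed that $\theta^t(K)=\theta^l(K)$ whenever $K$ is centrally symmetric. For triangles,
\[
\theta^t(T_2)=\theta^l(T_2)=\frac32 .
\]
Here the lattice value is due to I. F\'ary \cite{Fary} in 1950, and the translative value to J. Januszewski \cite{Januszewski} sixty years later. K. Sriamorn and F. Xue \cite{Sriamorn} extended the equality of the two densities to quarter-convex disks.

In $\E^3$, R. P. Bambah \cite{Bambah} determined $\theta^l(B_3)$ in 1954. Let
\[
O=\{(x,y,z):|x|+|y|+|z|\le1\}
\]
be the regular octahedron. In 2026, Y. Lian and F. Xue \cite{Lian} and F. Xue \cite{Xue} proved, respectively, that
\[
\theta^l(O)=\frac98\qquad\text{and}\qquad\theta^l(T_3)=\frac{125}{63},
\]
as R. Dougherty and V. Faber \cite{Dougherty} had conjectured. Both proofs depend on the lattice structure. For arbitrary translates, the first nontrivial bound for either solid was $\theta^t(T_3)>1+1.227\times10^{-3}$, obtained by Y. Li, M. Fu and Y. Zhang \cite{LFZ}. It was raised to $1.0075$ by A. Bezdek \cite{Bezdek} and to $27/16$ by J. Wang and F. Xue \cite{Wang}. For the octahedron, Y. Li, Y. Lian, M. Fu and Y. Zhang \cite{LLFZ} proved that
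\[
\theta^t(O)\ge1+6.6\times10^{-8}.
\]
We know of no published exact value of $\theta^t(K)$ in $\E^3$, apart from parallelohedra, where it is $1$, and cylinders, where the problem is a planar one.

In $\E^n$, C. A. Rogers \cite{Rogers} proved that $\theta^t(K)\le n\log n+n\log\log n+5n$ for $n\ge3$, and the order $n\log n$ is attained by suitable bodies \cite{OpenAI}. Lower bounds of order $n$ hold for balls \cite{CFR} and for simplices \cite{Wang}.

In this paper we determine $\theta^t(O)$. Let
\[
\Lambda=\tfrac23\left\{(x,y,z)\in\Z^3:x\equiv y\equiv z\ (\mathrm{mod}\ 2)\right\}
\]
be the body-centered cubic lattice of determinant $32/27$. Its Voronoi cell is the truncated octahedron
\[
P=O\cap\left[-\tfrac23,\tfrac23\right]^3 .
\]
Since $P\subset O$ and $\vol(O)=4/3$, the arrangement $O+\Lambda$ is a covering of density $9/8$.

\begin{thm}\label{main}
Every translative covering $O+X$ of $\E^3$ has density at least $9/8$. Consequently,
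\[
\theta^t(O)=\frac98 .
\]
A periodic covering $O+X$ has density $9/8$ if and only if $X$ is a translate of $\Lambda$.
\end{thm}

We do not use the theorem of Lian and Xue, so this gives a new proof of it as well. The lower bound comes from an inequality for finite arrangements. Let $T$ be the regular tetrahedron with vertices $(1,1,-1)$, $(1,-1,1)$, $(-1,1,1)$ and $(-1,-1,-1)$, so that $O=T\cap(-T)$. For a discrete set $X$, put
\[
E(X)=\left\{\bu:\bu+\tfrac13T\subset O+X\right\}.
\]

\begin{thm}\label{finite}
For every finite set $X\subset\E^3$,
\[
\vol(E(X))\le\frac89\,|X|\cdot\vol(O).
\]
\end{thm}

The idea of the proof is as follows. Normalize volume so that $\vol(O)=18$. To each point of $X$ we attach a fixed polytope of volume $10$, its \emph{core}, and eight \emph{wings}, which depend on the nearby points of $X$. Each wing has volume at most $3/2$. We show that almost every point of $E(X)$ lies in a core or in at least two wings. So each point of $X$ accounts for a volume of at most $10+\frac12\cdot8\cdot\frac32=16$.

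Three ingredients have precedents. Wang and Xue \cite{Wang} also slide a small simplex through the covered region and integrate a pointwise inequality. Their weight is a fixed function, whereas our wings adapt to $X$. The construction in Lemma \ref{four}, in which the facets of a simplex are pushed outwards until they meet points, comes from the theory of maximal lattice-free simplices of I. B\'ar\'any, R. Howe and H. E. Scarf \cite{BHS}, which is also used in \cite{Xue}. Finally, the wings were suggested by the counting of corners of staircase polygons in the plane \cite{Januszewski,Sriamorn}.

\section{Geometric Lemmas}
It is convenient to use four coordinates. The linear map
\[
(x,y,z)\longmapsto\tfrac32\,(x+y+z,\ -x-y+z,\ x-y-z,\ -x+y-z)
\]
identifies $\E^3$ with the hyperplane
\[
H=\{\bx=(x_1,x_2,x_3,x_4):x_1+x_2+x_3+x_4=0\}.
\]
Let $\be_1,\dots,\be_4$ be the standard basis of $\E^4$ and let $\one=(1,1,1,1)$. Under this identification,
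\begin{align}
O&=\left\{\bx\in H:|x_i|\le\tfrac32\text{ for all }i\right\},\label{O}\\
\tfrac13T&=\left\{\tfrac12\one-\bz:z_i\ge0\text{ for all }i,\ z_1+z_2+z_3+z_4=2\right\},\label{T}
\end{align}
and $\Lambda$ is generated by the four vectors $\one-4\be_i$. We measure volume in $H$ by Lebesgue measure in any three of the four coordinates; the result does not depend on which three are chosen. This multiplies the original volume by $27/2$, so in $H$ we have
\[
\vol(O)=18\qquad\text{and}\qquad\det\Lambda=16 .
\]

To deal with equal coordinates, we fix for each $i$ a translation-invariant strict linear order $\prec_i$ on $H$ such that
\[
x_i<y_i\ \Longrightarrow\ \bx\prec_i\by .
\]
Any lexicographic order that compares the $i$th coordinates first will do. Note that $\bx\prec_i\by$ implies $x_i\le y_i$.

Let $X\subset H$ be discrete. For $\bx\in X$ and $\bu\in H$, define the \emph{coordinates of $\bx$ at $\bu$} by
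\[
x_i(\bu)=x_i-u_i+1,\qquad 1\le i\le4 .
\]
Their sum is $4$. Put
\[
X_\bu=\{\bx\in X:x_i(\bu)\le3\text{ for all }i\}.
\]
The coordinates at $\bu$ of a point of $X_\bu$ lie in $[-5,3]$, so $X_\bu$ is finite. If three of them were negative, the fourth would exceed $4$. Hence
\begin{equation}\label{two}
\text{a point of $X_\bu$ has at most two negative coordinates at $\bu$.}
\end{equation}

The covering property enters the proof only through the next lemma.

\begin{lem}\label{cover}
Let $\bu\in E(X)$, and let $z_1,\dots,z_4$ be nonnegative numbers with sum $2$. Then some $\bx\in X_\bu$ satisfies $x_i(\bu)\ge-z_i$ for all $i$.
\end{lem}
\begin{proof}
By \eqref{T}, the point $\bu+\frac12\one-\bz$ lies in $O+\bx$ for some $\bx\in X$. By \eqref{O}, this says that $0\le x_i(\bu)+z_i\le3$ for all $i$. Since $z_i\ge0$, we also have $x_i(\bu)\le3$.
\end{proof}

The \emph{core} of $\bx\in X$ is the truncated tetrahedron
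\[
C_\bx=\{\bu\in H:0\le x_i(\bu)\le3\text{ for all }i\}.
\]
The conditions $x_i(\bu)\ge0$ define a tetrahedron of volume $4^3/6$. The conditions $x_i(\bu)\le3$ remove four disjoint corners, each of volume $1/6$. Thus
\begin{equation}\label{core}
\vol(C_\bx)=10 .
\end{equation}

Now let $(a,b,c,d)$ be an ordering of $1,2,3,4$. For $\bx\in X$ and $\bu\in H$, put
\begin{align*}
Y(\bu)&=\{\by\in X_\bu:\ \by\succ_a\bx,\ \ \by\prec_b\bx,\ \ \by\succ_c\bx,\ \ y_d(\bu)>0\},\\
\mu(\bu)&=\max\{y_b(\bu):\by\in Y(\bu)\},
\end{align*}
with $\mu(\bu)=-\infty$ if $Y(\bu)$ is empty. Both depend on $\bx$ and on the ordering. The \emph{wing} $W_\bx(a,b,c,d)$ is the set of all $\bu\in H$ such that
\begin{equation}\label{wing}
\bx\in X_\bu,\quad x_d(\bu)>0,\quad x_a(\bu)<0,\quad\mu(\bu)<0,\quad x_a(\bu)+\mu(\bu)\ge-1 .
\end{equation}
A wing is bounded and is described by finitely many linear inequalities, so it is measurable.

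\begin{lem}\label{volume}
Every wing has volume at most $3/2$.
\end{lem}
\begin{proof}
On $W=W_\bx(a,b,c,d)$ we have $-1<x_a(\bu)<0$ and $0<x_d(\bu)\le3$. Fix $\alpha\in(-1,0)$ and $\delta\in(0,3]$. The equations $x_a(\bu)=\alpha$ and $x_d(\bu)=\delta$ define a line in $H$. Suppose that two points
\[
\bu\qquad\text{and}\qquad\bu'=\bu+t(\be_b-\be_c),\quad t>0,
\]
of this line belong to $W$. Choose $\by\in Y(\bu')$ with $y_b(\bu')=\mu(\bu')$.

We claim that $\by\in Y(\bu)$. The three order conditions do not involve $\bu$, and the $a$th and $d$th coordinates of $\by$ are the same at $\bu$ and at $\bu'$. For the other two coordinates,
\[
y_c(\bu)=y_c(\bu')-t\le3\qquad\text{and}\qquad y_b(\bu)\le x_b(\bu)\le3,
\]
where the second estimate uses $\by\prec_b\bx$ and $\bx\in X_\bu$. This proves the claim. It follows from \eqref{wing} that
\[
0>\mu(\bu)\ge y_b(\bu)=\mu(\bu')+t\ge-1-\alpha+t .
\]
Hence $t<1+\alpha$. So on the intersection of $W$ with the line, the coordinate $x_c(\bu)$ stays in an interval of length $1+\alpha$. By Fubini's theorem,
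\[
\vol(W)\le\int_0^3\!\!\int_{-1}^0(1+\alpha)\,d\alpha\,d\delta=\frac32 .\qedhere
\]
\end{proof}

We call a point $\bu\in E(X)$ \emph{free} if it lies in no core and $x_i(\bu)\ne0$ for all $\bx\in X$ and all $i$. The last condition excludes only countably many planes.

\begin{lem}\label{four}
Let $\bu$ be free, and fix an ordering of the indices $1,2,3,4$. Then there are points $\bp^1,\bp^2,\bp^3,\bp^4\in X_\bu$ such that, with $z_i=-p^i_i(\bu)$, the following hold:
\begin{enumerate}
\item $z_i>0$ for all $i$, and $p^i_j(\bu)>0$ whenever $j$ comes after $i$ in the ordering;
\item $\bp^i\succ_j\bp^j$ whenever $i\ne j$;
\item no $\by\in X_\bu$ satisfies $\by\succ_i\bp^i$ for all four indices $i$;
\item $z_1+z_2+z_3+z_4\le2$.
\end{enumerate}
\end{lem}
\begin{proof}
After renaming the indices, we may assume that the ordering is $(1,2,3,4)$. For $k=1,2,3,4$ in turn, let $\bp^k$ be the $\prec_k$-largest element of the finite set
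\[
S_k=\{\by\in X_\bu:\ \by\succ_j\bp^j\text{ for all }j<k,\ \ y_j(\bu)>0\text{ for all }j>k\}.
\]
We check by induction on $k$ that $S_k\ne\varnothing$ and $p^k_k(\bu)<0$.

Lemma \ref{cover}, applied to the vector $2\be_k$, gives a point $\by\in X_\bu$ with $y_j(\bu)\ge0$ for all $j\ne k$. These inequalities are strict because $\bu$ is free. For $j<k$ we have $p^j_j(\bu)<0<y_j(\bu)$, and so $\by\succ_j\bp^j$. Hence $\by\in S_k$.

Suppose that $p^k_k(\bu)>0$. If $k=1$, then $\bu$ lies in the core of $\bp^1$, which is excluded. If $k>1$, then $\bp^k\in S_{k-1}$ and $\bp^k\succ_{k-1}\bp^{k-1}$, contrary to the choice of $\bp^{k-1}$. Therefore $p^k_k(\bu)<0$. This completes the induction and proves (1).

Statement (2) holds for $j<i$ by the definition of $S_i$, and for $j>i$ because $p^i_j(\bu)>0>p^j_j(\bu)$. A point $\by$ as in (3) would belong to $S_4$ and satisfy $\by\succ_4\bp^4$, which is impossible.

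Finally, suppose that $s=z_1+z_2+z_3+z_4>2$. Lemma \ref{cover}, applied to the numbers $2z_i/s$, gives $\by\in X_\bu$ with
\[
y_i(\bu)\ge-2z_i/s>-z_i=p^i_i(\bu)
\]
for all $i$. This contradicts (3), so (4) holds.
\end{proof}

\begin{lem}\label{pair}
Let $\bu$, $\bp^i$ and $z_i$ be as in Lemma \ref{four}. Let $(a,b,c,d)$ be any ordering of $1,2,3,4$, not necessarily the one used there. If
\[
z_a+z_b\le1,\qquad p^a_d(\bu)>0\qquad\text{and}\qquad p^b_d(\bu)>0,
\]
then $\bu\in W_{\bp^a}(a,b,c,d)$ or $\bu\in W_{\bp^b}(b,a,c,d)$.
\end{lem}
\begin{proof}
By Lemma \ref{four}(2), $\bp^a\ne\bp^b$. The statement is symmetric in $a$ and $b$, so we may assume that $\bp^b\succ_c\bp^a$. Consider $Y(\bu)$ and $\mu(\bu)$ for $\bx=\bp^a$ and the ordering $(a,b,c,d)$. By Lemma \ref{four}(2) we have $\bp^b\succ_a\bp^a$ and $\bp^b\prec_b\bp^a$. Hence $\bp^b\in Y(\bu)$.

On the other hand, every $\by\in Y(\bu)$ satisfies
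\[
\by\succ_a\bp^a,\qquad\by\succ_c\bp^a\succ_c\bp^c,\qquad\by\succ_d\bp^d,
\]
the last relation because $y_d(\bu)>0>p^d_d(\bu)$. By Lemma \ref{four}(3), the relation $\by\succ_b\bp^b$ must fail, and so $y_b(\bu)\le-z_b$. Therefore $\mu(\bu)=-z_b$. Since $x_a(\bu)=-z_a$, all the conditions in \eqref{wing} hold.
\end{proof}

\section{Translative coverings of octahedra}
Split the indices $1,2,3,4$ into two pairs, which we call \emph{blocks}. Let $\Pi$ be the set of the eight orderings $(a,b,c,d)$ in which $\{a,b\}$ and $\{c,d\}$ are the two blocks. Writing $\chi[A]$ for the indicator function of a set $A$, define
\[
F=\sum_{\bx\in X}\Bigl(\chi[C_\bx]+\frac12\sum_{\pi\in\Pi}\chi[W_\bx(\pi)]\Bigr).
\]
By \eqref{core} and Lemma \ref{volume}, the term belonging to each $\bx$ has integral at most
\begin{equation}\label{sixteen}
10+\frac12\cdot8\cdot\frac32=16 .
\end{equation}

\begin{lem}\label{point}
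$F(\bu)\ge1$ for almost every $\bu\in E(X)$.
\end{lem}
\begin{proof}
It is enough to consider a free point $\bu$. Let $I$ be the set of indices $d$ such that $\bu\in W_\bx(\pi)$ for some $\bx\in X$ and some $\pi\in\Pi$ whose last entry is $d$. Then $F(\bu)\ge|I|/2$, so we must show that $|I|\ge2$.

We claim that, for every $(a,b,c,d)\in\Pi$,
\begin{equation}\label{claim}
d\in I\qquad\text{or}\qquad\{a,b\}\cap I\ne\varnothing .
\end{equation}
Apply Lemma \ref{four} with the ordering $(c,a,b,d)$. Since $z_a+z_b+z_c+z_d\le2$, one of the following two cases occurs.

\smallskip
\noindent\textbf{Case 1. $z_a+z_b\le1$.} The index $d$ comes after $a$ and $b$, so $p^a_d(\bu)>0$ and $p^b_d(\bu)>0$. Lemma \ref{pair} gives $d\in I$.

\smallskip
\noindent\textbf{Case 2. $z_c+z_d\le1$.} The index $c$ comes first, so $p^c_a(\bu)>0$ and $p^c_b(\bu)>0$. Since $p^d_d(\bu)<0$, it follows from \eqref{two} that $p^d_b(\bu)>0$ or $p^d_a(\bu)>0$. In the first event, Lemma \ref{pair} for the ordering $(c,d,a,b)$ gives $b\in I$. In the second, Lemma \ref{pair} for the ordering $(c,d,b,a)$ gives $a\in I$.

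\smallskip
This proves \eqref{claim}. Every set of three indices consists of a block $\{a,b\}$ and one more index $d$. So $I$ meets every set of three indices, and therefore $|I|\ge2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{finite}}]
The set $E(X)$ is compact. By Lemma \ref{point} and \eqref{sixteen}, in $H$ we have
\[
\vol(E(X))\le\int_HF\le16\,|X|=\frac89\,|X|\cdot\vol(O).
\]
The resulting inequality does not depend on the normalization of volume.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
We first prove the lower bound, in the original coordinates. Let $O+X=\E^3$ and put $X_\ell=X\cap[-\ell,\ell]^3$ for $\ell>2$. Then $O+X_\ell$ covers $[-\ell+1,\ell-1]^3$, so $E(X_\ell)$ contains $[-\ell+2,\ell-2]^3$. By Theorem \ref{finite},
\[
|X_\ell|\cdot\vol(O)\ge\frac98\,(2\ell-4)^3 .
\]
Hence the density is at least $9/8$. The covering $O+\Lambda$ and its translates attain this value.

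It remains to treat the case of equality. We work in $H$ again. Let $O+X$ be a covering of density $9/8$, where $X$ consists of $m$ distinct translates of a lattice $L$. Then $E(X)=H$ and $\det L=16m$. The orders $\prec_i$ are translation-invariant, so translating $\bx$ by a vector of $L$ translates its core and its wings by the same vector. By \eqref{sixteen}, the integral of $F$ over a fundamental domain of $L$ is therefore at most $16m$. Comparing this with Lemma \ref{point}, we find that
\begin{equation}\label{equality}
F=1\text{ almost everywhere},\qquad\text{and}\qquad\vol(W_\bx(\pi))=\tfrac32
\end{equation}
for all $\bx\in X$ and $\pi\in\Pi$. This holds for every choice of the orders $\prec_i$ and every choice of the blocks. In particular, the second equation holds for all $24$ orderings $\pi$.

\smallskip
\noindent\textbf{Step 1.} For $\bv\in H$, put $\|\bv\|=\sum_i\max\{v_i,0\}=\sum_i\max\{-v_i,0\}$. We claim that
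\begin{equation}\label{sep}
\|\by-\bx\|\ge3\qquad\text{for all distinct }\bx,\by\in X .
\end{equation}
Suppose that $\bv=\by-\bx$ has $\|\bv\|<3$. Then $|v_i|<3$, so the four open intervals
\[
\bigl(\max\{-v_i,0\},\ 3-\max\{v_i,0\}\bigr)
\]
are nonempty. Their left endpoints sum to $\|\bv\|<4$ and their right endpoints sum to $12-\|\bv\|>4$. Hence the points $\bu$ for which each $x_i(\bu)$ lies in the $i$th interval form a nonempty open subset of $H$. This subset lies in $C_\bx\cap C_\by$, so $F\ge2$ on it, contrary to \eqref{equality}.

\smallskip
\noindent\textbf{Step 2.} Fix $\bx\in X$ and an index $b$. We show that for each $c\ne b$ there is a point $\by\in X$ for which $\bv=\by-\bx$ has the following properties:
\begin{equation}\label{neighbor}
\begin{gathered}
v_b=-3,\qquad v_c\le1,\qquad v_i\ge0\text{ for all }i\ne b,\\
\text{and at least two coordinates of $\bv$ are positive.}
\end{gathered}
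\end{equation}
For each $i\ne b$, choose $\prec_i$ to be a lexicographic order that compares the $i$th coordinates first and the $b$th coordinates second. Let $a$ and $d$ be the two indices other than $b$ and $c$.

The wing $W=W_\bx(a,b,c,d)$ has volume $3/2$. By the proof of Lemma \ref{volume}, it meets the line $x_a(\bu)=\alpha$, $x_d(\bu)=\delta$ for almost every $(\alpha,\delta)\in(-1,0)\times(0,3)$. So there are points $\bu_n\in W$ with $x_a(\bu_n)\to-1$ and $x_d(\bu_n)\to0$. By \eqref{wing}, $\mu(\bu_n)\to0$. Since $W$ is bounded and $X$ is discrete, we may pass to a subsequence for which $\bu_n$ converges to a point $\bu$, and the maximum $\mu(\bu_n)$ is attained by the same point $\by\in Y(\bu_n)$ for all $n$. In the limit we have $\bx,\by\in X_\bu$ and
\[
x_a(\bu)=-1,\qquad x_d(\bu)=0,\qquad y_b(\bu)=0,\qquad y_d(\bu)\ge0 .
\]
Thus $v_d\ge0$. The relations $\by\succ_a\bx$ and $\by\succ_c\bx$ give $\by\ne\bx$ and $v_a,v_c\ge0$. By \eqref{sep},
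\[
3\le\|\bv\|=-v_b=x_b(\bu)\le3 .
\]
Hence $v_b=-3$. Since $v_b<0$, our choice of $\prec_a$ and $\prec_c$ now forces $v_a>0$ and $v_c>0$. Finally, $x_c(\bu)=4-(-1)-3-0=2$ and $y_c(\bu)\le3$, so $v_c\le1$. This proves \eqref{neighbor}.

\smallskip
\noindent\textbf{Step 3.} Let $\bv$ and $\bv'$ be the vectors obtained in Step 2 for two values of $c$. Each is positive in at least two of the three coordinates other than the $b$th, so they have a positive coordinate in common. Therefore
\[
\|\bv-\bv'\|=3-\sum_{i\ne b}\min\{v_i,v_i'\}<3,
\]
and \eqref{sep} gives $\bv=\bv'$. So one vector $\bv$ satisfies $v_c\le1$ for all three indices $c\ne b$. These three coordinates sum to $3$, and hence $\bv=\one-4\be_b$.

We have shown that $X+(\one-4\be_b)\subset X$ for $b=1,2,3,4$. These four vectors generate $\Lambda$ and their sum is zero, so $X+\Lambda=X$. Each translate of $\Lambda$ contained in $X$ contributes $9/8$ to the density. Therefore $X$ is a single translate of $\Lambda$.
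\end{proof}

Theorem \ref{main} determines the translative covering density of an infinite family of convex bodies, which need not be polytopes or centrally symmetric.

\begin{cor}
If $K$ is a convex body in $\E^3$ with $P\subset K\subset O$, then
\[
\theta^t(K)=\theta^l(K)=\frac{\vol(K)}{\vol(P)} .
\]
\end{cor}
\begin{proof}
Since $P\subset K$, the arrangement $K+\Lambda$ is a covering of density $\vol(K)/\vol(P)$. If $K+X$ is any covering, then so is $O+X$. Hence $K+X$ has density at least $\frac98\vol(K)/\vol(O)=\vol(K)/\vol(P)$.
\end{proof}

It also gives the asymptotic density of optimal covering codes in $\Z^3$ with the Lee metric. For linear codes, that is, for sublattices, this follows from \cite{Dougherty} and \cite{Lian}.

\begin{cor}
Let $\rho_k$ be the infimum of the lower densities of the sets $X\subset\Z^3$ such that every point of $\Z^3$ is within $\ell_1$-distance $k$ of $X$. Then $k^3\rho_k\to27/32$ as $k\to\infty$.
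\end{cor}
\begin{proof}
For such a set $X$, the arrangement $(k+\frac32)O+X$ covers $\E^3$. So Theorem \ref{main} gives $\rho_k\ge\frac{27}{32}(k+\frac32)^{-3}$. For $k\ge2$ and $m=\lfloor2k/3\rfloor$, the lattice $\frac{3m}{2}\Lambda\subset\Z^3$ has the required property, and hence $\rho_k\le1/(4m^3)$.
\end{proof}

\begin{rem}
The argument does not determine $\theta^t(T_3)$. For a covering by tetrahedra, the point given by Lemma \ref{cover} need not satisfy $x_i(\bu)\le3$, and this bound is used in \eqref{two}, \eqref{core} and Lemma \ref{volume}. Whether $\theta^t(T_3)=125/63$ remains open.
\end{rem}

\end{document}
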